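\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\D{\mathbb D}
\newcommand\cS{\mathcal S}
\newcommand\cQ{\mathcal Q}
\newcommand\cX{\mathcal X}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\db{\overline\partial}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\Log{\operatorname{Log}}

\begin{document}

\title[From boundary crossings to conformal invariance]{From boundary crossings to conformal invariance in the planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

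\begin{abstract}
We prove that conformal invariance of the planar Ising model can be tested on the boundary of a single disc. Consider any sequence of finite planar ferromagnets, with no assumption on degrees, couplings or geometry. If the crossing probabilities between boundary arcs are asymptotically M\"obius invariant, with boundary exponent $\frac12$, then the graphs have $s$-embeddings whose origami maps tend to zero. In these embeddings, the crossing probability of every conformal rectangle converges to the Chelkak--Smirnov formula.

We also prove an inverse theorem for the quasiconformal scaling limits found by Mahfouf. The fermionic correlations outside a disc determine the limiting spacelike surface inside it, and any planar ferromagnet that reproduces these correlations has an $s$-embedding converging to that surface. Both results rest on a Gleason--Kahane--\.Zelazko theorem for the conjugate Beltrami equation.
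\end{abstract}

\maketitle

\section{Introduction}

\subsection{General context}
How can one tell whether the Ising model on a large weighted planar graph is conformally invariant? Such a graph has no preferred drawing, so an answer must produce the complex structure as well as the limit.

For critical square and isoradial lattices the drawing is given in advance, and conformal invariance is due to Smirnov \cite{Smi} and Chelkak--Smirnov \cite{CS}. For general weights, Chelkak \cite{Che} introduced $s$-embeddings, which are special cases of the $t$-embeddings of \cite{KLRR,CLR}. An $s$-embedding $\cS$ comes with a real function $\cQ$, the origami map, and $(\cS,\cQ)$ is a discrete surface in the Minkowski space $\R^{2,1}$.

The existing theory derives properties of the model from properties of this surface. For grids of bounded geometry, FK interfaces have a conformally invariant limit when the surface is flat \cite{Che} or maximal \cite{Par}. Crossing estimates hold when it is uniformly spacelike and not too degenerate \cite{Mah23}, and they hold in a strong form under bounded geometry \cite{CW}. Mahfouf \cite{Mah25} treated an arbitrary limit $\cQ\to\vartheta$ with Lipschitz constant smaller than $1$. He showed that full-plane fermions then converge to kernels of a conjugate Beltrami equation determined by $\vartheta$.

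All these statements assume that a good $s$-embedding has been found, which leaves two questions. Must a conformally invariant model have one? And is the limiting surface determined by the scaling limit, or is it only a feature of the method? We answer both, and in both cases information from the boundary is enough.

\subsection{Networks, $s$-embeddings and crossing probabilities}
A \emph{network} $G$ is a finite connected graph drawn in a closed disc, with couplings $J_e>0$ and with $N\ge2$ vertices on the boundary circle. Its vertices $G^\circ$ carry spins, with Gibbs weight $\exp(\sum_{e=vv'}J_e\sigma_v\sigma_{v'})$. We require that every edge lies on a simple path between two distinct boundary spins. This loses no generality, since deleting the other edges does not change the law of the remaining spins.

Let $G^\bullet$ be the set of faces, including the $N$ faces that touch the circle. The incidence graph $\Lambda(G)$ on $G^\circ\cup G^\bullet$ is a quadrangulation of a disc. Its edges are called \emph{corners}, and its faces, the \emph{quads}, correspond to the edges of $G$. An $s$-embedding $\cS:\Lambda(G)\to\C$ maps each quad to a positively oriented tangential quadrilateral whose shape encodes the coupling; see Section~\ref{sec:notation}. It is \emph{proper over} a set if these quadrilaterals cover the set without overlapping in it. The origami map is defined by
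\[
\cQ(v^\bullet)-\cQ(v^\circ)=|\cS(v^\bullet)-\cS(v^\circ)|\qquad\text{for }v^\bullet\sim v^\circ .
\]

Suppose that the boundary spins lie on the unit circle, and let $a_1,\dots,a_4$ be distinct points of the circle in counterclockwise order. Merge the spins of the arc $[a_1,a_2]$ into one spin and those of $[a_3,a_4]$ into another. We write $C_G(a_1,\dots,a_4)$ for the correlation of these two spins. By the Edwards--Sokal coupling, it is the probability of an FK crossing between the two separately wired arcs. Set
\begin{equation}\label{eq:P}
u=\frac{|a_1-a_2|\,|a_3-a_4|}{|a_1-a_3|\,|a_2-a_4|}\in(0,1),\qquad
P(u)=\frac{\sqrt u}{1+\sqrt{1-u}} .
\end{equation}
The function $P$ is the crossing formula of \cite{CS}, written for these boundary conditions.

A \emph{conformal rectangle} $R$ is a Jordan domain with four marked boundary points. Its cross-ratio $u(R)$ is defined by mapping it conformally to $\D$. Given $s$-embeddings $\cS_n$ of networks $G_n$, an \emph{approximation} $R_n$ of $R$ is the part of $G_n$ bounded by a simple cycle of $\Lambda(G_n)$ with four marked corners, such that the images of the four arcs converge uniformly, up to reparametrization, to the four sides of $R$. We define $C(R_n)$ as above, by wiring the first and the third arc.

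\section{Main Results}

\subsection{Results in the disc}
Our first theorem assumes nothing about the interior of the graphs.

\begin{theorem}\label{thm:disc}
Let $(G_n)$ be networks whose boundary spins lie on the unit circle, with the largest gap between them tending to zero. Assume that there are a function $\Pi$ and a constant $c_0>0$ such that
\begin{itemize}
\item[(M)] $C_{G_n}(a_1,\dots,a_4)\to\Pi(u)$ for all $a_1,\dots,a_4$ as above;
\item[(E)] $\Pi(u)\sim c_0\sqrt u$ as $u\to0$.
\end{itemize}
Then there are $s$-embeddings $\cS_n$ of $G_n$ with the following properties.
\begin{enumerate}
\item One has $\max|\cQ_n|\to0$. Uniformly, $\cS_n$ sends each boundary spin to within $o(1)$ of its position on the circle. Over each compact subset of $\D$, the embedding $\cS_n$ is proper for large $n$.
\item For every conformal rectangle $R\subset\D$ and every approximation $R_n$ of $R$,
\[
C(R_n)\longrightarrow P(u(R)).
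\]
\end{enumerate}
In particular $\Pi=P$ and $c_0=\frac12$.
\end{theorem}

Assumption (M) is invariance under the three-dimensional M\"obius group of one disc. Assumption (E) says that a boundary spin has scaling dimension $\frac12$. Some assumption of this kind is needed, since (M) holds at high temperature with $\Pi=0$. The conclusion is invariance under all conformal maps between subdomains, together with the exact formula.

Item (1) implies that the mesh of $\cS_n$ tends to zero. It also shows that every such model has an asymptotically flat $s$-embedding, so flatness is necessary for conformal invariance. The embedding is an explicit combination of boundary-to-bulk fermionic correlations.

\subsection{Results in the full plane}\label{sub:plane}
We now work in the setting of \cite{Mah25}. Let $\cS^\delta$, $\delta\to0$, be proper $s$-embeddings of infinite graphs $G^\delta$ covering the plane, satisfying the following two conditions.
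\begin{itemize}
\item \textsc{Lip}$(\kappa,\delta)$, with a fixed $\kappa<1$: one has $|\cQ^\delta(v)-\cQ^\delta(v')|\le\kappa|\cS^\delta(v)-\cS^\delta(v')|$ whenever $|\cS^\delta(v)-\cS^\delta(v')|\ge\delta$.
\item \textsc{Exp-Fat}: for some $\rho(\delta)\to0$, the vertex-connected clusters of quads with inradius smaller than $\delta e^{-\rho(\delta)/\delta}$ have diameter at most $\rho(\delta)$.
\end{itemize}
Assume that $\cQ^\delta\to\vartheta$ locally uniformly. For a corner $a$ of length $\delta_a$, let $F^\delta_{(a)}$ be the $s$-holomorphic function attached to the Kadanoff--Ceva correlator $c\mapsto\delta_a^{-1/2}\langle\chi_c\chi_a\rangle$. By \cite{Mah25}, these functions converge to kernels $\pi^{-1}F^{[\eta]}_\vartheta(\cdot,a)$, where $\eta$ records the limiting direction of the corner.

Let $\widetilde G^\delta$ be any $2$-connected planar ferromagnet obtained from $G^\delta$ by replacing what lies inside a simple cycle of $\Lambda(G^\delta)$ contained in $\D$ by another finite graph. Its correlators, taken in the wired infinite-volume limit, define $s$-holomorphic functions $\widetilde F^\delta_{(a)}$ on the part of $\cS^\delta$ outside $\D$.

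\begin{theorem}\label{thm:plane}
Assume that $\widetilde F^\delta_{(a^\delta)}-F^\delta_{(a^\delta)}\to0$ locally uniformly in $\{1<|z|<3\}$ whenever the corners $a^\delta$ converge to a point of $\{3<|a|<4\}$. Let $\gamma^\delta$ be simple cycles of $\Lambda(G^\delta)$ that surround $\D$ and lie within $o(1)$ of $\{|z|=2\}$. Then, for small $\delta$, the part of $\widetilde G^\delta$ inside $\gamma^\delta$ has an $s$-embedding $\widetilde\cS^\delta$ such that
\[
\max_v\big|\widetilde\cQ^\delta(v)-\vartheta(\widetilde\cS^\delta(v))\big|\to0,
\qquad
\max_{v\in\gamma^\delta}\big|\widetilde\cS^\delta(v)-\cS^\delta(v)\big|\to0 .
\]
Over each compact subset of $2\D$, it is proper for small $\delta$.
\end{theorem}

No regularity is assumed on $\vartheta$ beyond the Lipschitz bound, and none on the inserted graph. The inserted graph is forced to satisfy \textsc{Lip}$(\kappa',o(1))$ for every $\kappa'\in(\kappa,1)$ in its new embedding. The hypothesis holds trivially if $\widetilde G^\delta$ is obtained by star-triangle moves inside $\D$, however many. We also obtain that the scaling limits of \cite{Mah25} determine the surface.

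\begin{corollary}\label{cor:inj}
Let $\vartheta_1,\vartheta_2$ be $\kappa$-Lipschitz functions, $\kappa<1$, that agree outside $\D$. If $F^{[1]}_{\vartheta_1}(z,a)=F^{[1]}_{\vartheta_2}(z,a)$ for all distinct $z,a\notin\overline\D$, then $\vartheta_1=\vartheta_2$.
\end{corollary}

\subsection{New ingredients, related works and open questions}
The proofs use no regularity theory on the unknown graph. Fix one of its vertices. Evaluating the primitives of fermions at this vertex gives, in the limit, a real-linear functional $T$ on continuum solutions. A discrete argument principle shows that $T(g)$ lies in the range of $g$ for every solution $g$. We prove that such a functional is the evaluation at a point (Theorem~\ref{thm:GKZ}), and this point is the position of the vertex on the surface.

For holomorphic functions, the last statement is the theorem of Gleason \cite{Gle} and Kahane--\.Zelazko \cite{KZ}, in the real-linear form of Kowalski--S{\l}odkowski \cite{KS}. For measurable coefficients we build on the solution of Calder\'on's problem by Astala and P\"aiv\"arinta \cite{AP}. The exponential solutions, their asymptotics and the final degree argument are theirs; we include proofs because our coefficient is complex. Their theorem compares two uniformly elliptic equations, and \cite{ALP} relaxes this under integrability conditions. Here one of the two objects satisfies no ellipticity bound at all. What replaces it is the decay in mean square of the scattering transform. We deduce this from an identity familiar in Davey--Stewartson scattering theory (see \cite{BC}).

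On the discrete side, Galashin and Pylyavskyy \cite{GP} proved that the exact matrix of boundary correlations determines a reduced network up to star-triangle moves. This does not control limits, since the moves displace vertices and their number is unbounded. Criteria for the existence of embeddings of finite graphs, related to Lemma~\ref{lem:angles}, appear in \cite{KLRR,Gal}. The four-point observable of Section~\ref{sub:cross} comes from \cite{CS}, and the comparison argument there is a variant of the comparison principle in \cite[Section~2]{Che}, which is due to Park.

We do not prove convergence of interfaces or of bulk spin correlations, and we obtain no rates. We expect that (M) can hold with other exponents in (E), corresponding to a constant mass on the hyperbolic plane. It would be interesting to classify these limits.

\section{Notation and the $s$-embedding formalism on a network}\label{sec:notation}

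\subsection{Solutions and their primitives}
We follow \cite[Section~2]{Che}. Corners are lifted to the double cover that branches around every quad and every interior vertex of $\Lambda(G)$. A \emph{spinor} takes opposite values at the two lifts of a corner. When we pass between adjacent corners of a quad, we use neighbouring lifts.

For a quad $z$ with coupling $J$, define $\phi_z\in(0,\frac\pi2)$ by $\tan(\phi_z/2)=\tanh J$. (In the usual notation, $\phi_z=\frac\pi2-\theta_z$.) List its corners $c_1,\dots,c_4$ counterclockwise, with $c_1$ and $c_2$ sharing a spin. A real spinor $X$ satisfies the propagation equation on $z$ if and only if, for some $w_z(X)\in\C$,
\begin{equation}\label{eq:prop}
X(c_j)=\Re\big(w_z(X)e^{it_j}\big),\qquad (t_1,\dots,t_4)=(0,\phi_z,\tfrac\pi2,\tfrac\pi2+\phi_z).
\end{equation}
One more step leads to the other lift of $c_1$, with $t=\pi$. A \emph{solution} is a spinor satisfying this on every quad; complex solutions are defined by linearity. If $c',c''$ are the two corners of $z$ adjacent to $c$, then $X(c)=X(c')\cos\tau+X(c'')\sin\tau$ for some $\tau\in(0,\frac\pi2)$. Hence
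\begin{equation}\label{eq:grow}
X(c)\ne0\ \text{ and }\ X(c)X(c')\le0\quad\Longrightarrow\quad X(c'')/X(c)>1 .
\end{equation}

Two solutions $X,Y$ have a bilinear primitive $H[X,Y]$ on $\Lambda(G)$. It is defined up to a constant by
\[
H[X,Y](v^\bullet)-H[X,Y](v^\circ)=X(c)Y(c),\qquad c=(v^\bullet v^\circ).
\]
For real solutions put $D_z(X,Y)=\Im(\overline{w_z(X)}w_z(Y))$. We call a complex solution $\cX=X+iY$ \emph{positive} on $z$ if $D_z(X,Y)>0$. In that case $\cX(c_j)$ is the image of $e^{-it_j}$ under an orientation-preserving real-linear map, so $\arg\cX$ decreases by $\pi$ in four steps around $z$. The functions
\[
\cS=H[\cX,\cX],\qquad \cQ=H[\cX,\overline\cX]
\]
then map $z$ to a positively oriented tangential quadrilateral, whose angles are twice these four steps. If $D_z(X,Y)<0$, the orientation is reversed. An \emph{$s$-embedding} is the map $\cS$ associated with a solution that is positive on all quads. The number of quadrilaterals covering a generic point is then the winding number of the boundary polygon around it.

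\subsection{Boundary solutions and positivity}
Let $\sigma_1,\dots,\sigma_N$ be the boundary spins in counterclockwise order, and let $c_j^-,c_j^+$ be the boundary corners just before and just after $\sigma_j$. Lift $c_j^+$ by turning from $c_j^-$ around $\sigma_j$ inside the network. Give $c_{j+1}^-$ the lift \emph{opposite} to the one reached from $c_j^+$ by turning around their common face. Put
\[
M_{ij}=\langle\sigma_i\sigma_j\rangle,\qquad A_{ij}=\sgn(i-j)M_{ij}.
\]
The Kadanoff--Ceva observable $X^{(i)}(c)=\langle\chi_c\,\sigma_i\mu_{\rm out}\rangle$ is a solution \cite{CCK}. It has modulus $M_{ij}$ at $c_j^\pm$. It keeps its sign along the outer face and changes sign around each $\sigma_j$, $j\ne i$. With our lifts, this says that $X=\sum_iy_iX^{(i)}$ satisfies
\begin{equation}\label{eq:bdry}
X(c_j^\pm)=y_j\pm(Ay)_j .
\end{equation}
This description (compare \cite{GP}) does not need the path condition in the definition of a network.

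\begin{lemma}\label{lem:griffiths}
For $i<j$ one has $D_z(X^{(i)},X^{(j)})=2\,\partial M_{ij}/\partial\phi_z\ge0$. For each $z$, the inequality is strict for some pair $i<j$. Consequently, if $y\in\C^N$ and $\Im(\overline y_iy_j)>0$ for all $i<j$, then $\sum_iy_iX^{(i)}$ is positive on all quads.
\end{lemma}

\begin{proof}
Let $X=X^{(i)}$, and let $Y$ be $X^{(j)}$ for the network in which $\phi_z$ is replaced by $\phi'$. Write $M'$ for the correlations of that network. Sum $\sum_{l=1}^4(-1)^lX(c_l)Y(c_l)$ over all quads. Interior corners cancel, so by \eqref{eq:bdry} the total is $2(M_{ij}-M'_{ij})$. By \eqref{eq:prop}, only $z$ contributes, and it gives
\[
\Re\big[w_z(X)\overline{w_z(Y)}\,(e^{i(\phi_z-\phi')}-1)\big].
\]
Dividing by $\phi_z-\phi'$ and letting $\phi'\to\phi_z$ proves the identity.

Let $vv'$ be the edge of $z$. The derivative is a positive multiple of the covariance of $\sigma_i\sigma_j$ and $\sigma_v\sigma_{v'}$. With an independent copy $\sigma'$ and $\tau=\sigma\sigma'$, this covariance equals $\mathbb E[\sigma_i\sigma_j\sigma_v\sigma_{v'}(1-\tau_v\tau_{v'})]$. Given $\tau$, the spins $\sigma$ form a ferromagnet with couplings $J_{xx'}(1+\tau_x\tau_{x'})$, so every $\tau$ contributes nonnegatively. Suppose that a simple path from $\sigma_i$ to $\sigma_j$ passes through $v$ and then $v'$. The configuration $\tau$ that equals $-1$ exactly on the path from $\sigma_i$ to $v$ then contributes positively. The last claim follows by bilinearity.
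\end{proof}

\begin{lemma}\label{lem:angles}
Let $\cX$ be a complex solution that is positive on all quads having a boundary vertex. Assume that the angles of these quads at the boundary vertices add up to $(2N-2)\pi$. Then $\cX$ is positive on all quads.
\end{lemma}

\begin{proof}
This sum of angles is a multiple of $2\pi$, so the hypothesis is an open condition on $\cX$. By Lemma~\ref{lem:griffiths}, no form $D_z$ vanishes identically. Assume first that $D_z(\Re\cX,\Im\cX)\neq0$ for all $z$.

Around an interior vertex the spinor changes sign, so the oriented angles add up to $2\pi$ modulo $4\pi$. The unoriented angles therefore add up to at least $2\pi$, with equality only if the adjacent quads all have the same orientation. By Euler's formula, the number of quads exceeds the number of interior vertices by $N-1$. Summing all angles, we find that equality holds at every interior vertex. By connectivity all quads are positive.

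In general, it follows that the quadratic form $D_z(\Re\cX,\Im\cX)$ is nonnegative near the given solution. This form is indefinite, so it has no local minimum at a zero. Hence it is positive at the given solution.
\end{proof}

\subsection{A discrete argument principle}

\begin{lemma}\label{lem:degree}
Let $\cX$ be positive on all quads, let $X$ be a real solution, and let $I=2H[\cX,X]$. For every vertex $v$, either $I(v)$ lies on the polygon $I(\partial\Lambda)$, or this polygon has positive winding number around $I(v)$.
\end{lemma}

\begin{proof}
The opposite statement is an open condition on $X$. After adding a small multiple of $\Re(\alpha\cX)$ for a generic $\alpha\in\C$, we may assume that $X$ has no zeros.

By \eqref{eq:prop}, $X$ changes sign exactly once around each quad, at one of the four vertices. Cut the quad along the diagonal through that vertex. Each of the two triangles has two sides that are consecutive corners $c,c'$ with $X(c)X(c')>0$. The signed area of its image under $I$ is
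\[
2X(c)X(c')\Im\big(\cX(c)\overline{\cX(c')}\big)>0 .
\]
Thus the winding number of $I(\partial\Lambda)$ around a generic point is the number of triangles covering it. Every $I(v)$ is a vertex of such a triangle.
\end{proof}

\section{A functional with values in the range is a point evaluation}

Let $\vartheta$ be a compactly supported $\kappa$-Lipschitz function, $\kappa<1$. Let $V_\vartheta$ be the real vector space of continuous functions $g\in W^{1,2}_{\rm loc}(\C)$ such that
\begin{equation}\label{eq:V}
dg=f\,dz+\overline f\,d\vartheta\qquad\text{for some } f\in L^2_{\rm loc}.
\end{equation}
It contains the constants and the functions $\alpha z+\overline\alpha\vartheta$, $\alpha\in\C$. The space $V_0$ consists of the entire functions.

\begin{theorem}\label{thm:GKZ}
Let $K\subset\C$ be compact, and let $T:V_\vartheta\to\C$ be a real-linear map such that $T(g)\in g(K)$ for all $g$. Then there is a point $p\in K$ such that $T(g)=g(p)$ for all $g\in V_\vartheta$ of polynomial growth.
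\end{theorem}

Let $\zeta$ be a conformal coordinate for the metric $|dz|^2-d\vartheta^2$, normalized to be a multiple of $z+O(1)$ at infinity. In this coordinate, \eqref{eq:V} is equivalent to
\begin{equation}\label{eq:belt}
\db g=\nu\,\overline{\partial g},\qquad \nu=\vartheta_{\overline\zeta}/\overline{z_\zeta},\qquad \|\nu\|_\infty<1;
\end{equation}
see \cite[Section~3]{Mah25}. We rescale so that $\nu$ is supported in $\overline\D$. In the next two subsections we call this coordinate $z$.

We use the following standard facts \cite{AIM}. A solution of \eqref{eq:belt} is quasiregular. It factors as $h\circ\Phi$, with $h$ entire and $\Phi(z)=z+O(1/z)$ a quasiconformal map that is conformal outside $\overline\D$. In particular, solutions obey the argument principle and Liouville's theorem. The maps $\Phi$ and their inverses form compact families for uniform convergence, and they map subsets of $\D$ of small area to sets of uniformly small area. We write $\cC$ and $\cB=\partial\cC$ for the Cauchy and Beurling transforms.

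\subsection{Exponential solutions}

\begin{lemma}[after \cite{AP}]\label{lem:exp}
For $k,\alpha\in\C$ there is a unique solution $g_{k,\alpha}$ of \eqref{eq:belt} with $e^{-kz}g_{k,\alpha}\to\alpha$ at infinity. It is real-linear in $\alpha$ and smooth in $k$. For $k,\alpha\ne0$ one has $g_{k,\alpha}=\alpha e^{k\Phi_{k,\alpha}}$, with $\Phi_{k,\alpha}$ a map as above. Moreover, $\sup_{z,\alpha}|\Phi_{k,\alpha}(z)-z|\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
If $\alpha=0$, a nonzero solution would have negative winding number on large circles. This gives uniqueness.

For existence, put $e_k(z)=e^{\overline{kz}-kz}$ and fix $q>2$ with $\|\nu\|_\infty\|\cB\|_{L^q}<1$. We look for $g=e^{kz}(\alpha+\cC\omega)$ with $\omega\in L^q(\D)$. The equation becomes
\[
\omega-\nu e_k\overline{\cB\omega}-\nu e_k\overline{k\,\cC\omega}=\nu e_k\overline{k\alpha}.
\]
The operator on the left is the sum of an invertible operator and a compact one, and it is injective by uniqueness. It is therefore invertible, and it depends smoothly on $k$. In the factorization $g=h\circ\Phi$, the entire function $e^{-kw}h(w)$ tends to $\alpha$ at infinity. Hence $h(w)=\alpha e^{kw}$.

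Now let $k_n\to\infty$ and $\alpha_n\ne0$. The inverse $\Psi_n$ of $\Phi_{k_n,\alpha_n}$ solves the linear equation
\[
\db\Psi_n=m_ne_{k_n}\partial\Psi_n,\qquad m_n=-\frac{\overline{k_n\alpha_n}}{k_n\alpha_n}\,\nu\circ\Psi_n .
\]
Pass to a subsequence along which $\Psi_n$ and the arguments of $k_n$ and $\alpha_n$ converge. Approximating $\nu$ in measure by continuous functions, we see that $m_n$ converges in measure. These functions are uniformly bounded and supported in a fixed disc.

The Neumann series $\db\Psi_n=\sum_{j\ge0}(m_ne_{k_n}\cB)^j(m_ne_{k_n})$ converges in $L^2$, uniformly in $n$. Its $j$-th term equals
\[
e_{k_n}^{j+1}\;m_n\cB_{n,j}\,m_n\cdots\cB_{n,1}\,m_n,\qquad \cB_{n,l}=e_{k_n}^{-l}\,\cB\, e_{k_n}^{l}.
\]
The symbol of $\cB_{n,l}$ is $\overline\xi/\xi$ translated by a vector that tends to infinity in a convergent direction. So $\cB_{n,l}$ converges strongly to a constant. The $j$-th term is thus $e_{k_n}^{j+1}$ times a sequence that converges in $L^2$, and it tends weakly to zero. Hence $\lim\Psi_n$ is entire, so it is the identity.
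\end{proof}

Write $g_{k,\alpha}=\alpha E+\overline\alpha E^\star$. For $|z|>1$ we have expansions
\[
E(z,k)=e^{kz}\big(1+\beta(k)z^{-1}+\cdots\big),\qquad E^\star(z,k)=e^{kz}\big(r(k)z^{-1}+\cdots\big).
\]
For $\alpha\neq0$ the function $g_{k,\alpha}$ has no zeros. So $|E^\star|\ne|E|$, and the behaviour at infinity gives $|E^\star|<|E|$ everywhere. By the Schwarz lemma, applied to $E^\star/E$ on $\{|z|>1\}$, we have $|r|\le1$.

Let $\log E$ be the continuous branch that is $kz+o(1)$ as $z\to\infty$. For $|\alpha|=1$,
\[
k\Phi_{k,\alpha}=\log E+\Log(1+\overline\alpha^2E^\star/E).
\]
The last term has mean zero over $\alpha$. By Lemma~\ref{lem:exp}, both $\log E-kz$ and this last term are therefore $o(k)$, uniformly in $z$ and $\alpha$. We draw two consequences. First, $\beta(k)=o(k)$, by Cauchy's estimate. Second, for $\lambda=\pm1$, the function $E+\lambda\overline{E^\star}$ has a logarithm $\ell^\lambda_z(k)$, continuous in $(z,k)$, with $\ell_z^\lambda(0)=0$ and
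\begin{equation}\label{eq:ell}
\sup_z|\ell^\lambda_z(k)-kz|<\infty\ \text{ for each } k,\qquad \sup_z|\ell^\lambda_z(k)-kz|=o(k).
\end{equation}

\begin{lemma}\label{lem:dbar}
Writing $k=k_1+ik_2$, one has
\begin{equation}\label{eq:k}
\tfrac12\big(\partial_{k_1}g_{k,\alpha}+\partial_{k_2}g_{k,i\alpha}\big)=g_{k,\,r(k)\overline\alpha}.
\end{equation}
Equivalently, $\partial_{\overline k}E=\overline rE^\star$ and $\partial_kE^\star=rE$. Moreover,
\begin{equation}\label{eq:decay}
\int_{|k|<t}|r(k)|^2\,dk_1dk_2=o(t^2)\qquad\text{as }t\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
The left side of \eqref{eq:k} solves \eqref{eq:belt}. It equals $\alpha\,\partial_{\overline k}E+\overline\alpha\,\partial_kE^\star$, which is $e^{kz}(r\overline\alpha+O(1/z))$. So \eqref{eq:k} follows from uniqueness. Comparing the coefficients of $e^{kz}/z$ in $\partial_{\overline k}E=\overline rE^\star$ gives $\partial_{\overline k}\beta=|r|^2$. The integral in \eqref{eq:decay} thus equals $\frac1{2i}\oint_{|k|=t}\beta\,dk$, which is $o(t^2)$.
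\end{proof}

\subsection{Proof of Theorem \ref{thm:GKZ}}
Since $|T(g)|\le\sup_K|g|$, the map $T$ commutes with derivatives in $k$. Write $T(g_{k,\alpha})=\alpha E_T(k)+\overline\alpha E_T^\star(k)$. This number is nonzero for $\alpha\ne0$, and it equals $\alpha$ at $k=0$. Hence $|E^\star_T|<|E_T|$ for all $k$. Applying $T$ to \eqref{eq:k} shows that $(E_T,E_T^\star)$ satisfies the same equations in $k$ as $(E,E^\star)$.

Fix $\lambda=\pm1$. Let $\ell_T=\ell_T^\lambda$ be the continuous logarithm of $E_T+\lambda\overline{E_T^\star}$ with $\ell_T(0)=0$, and write $\ell_z=\ell_z^\lambda$. Both $\ell=\ell_T$ and $\ell=\ell_z$ satisfy
\begin{equation}\label{eq:logeq}
\partial_{\overline k}\ell=\lambda\,\overline r\,e^{-2i\Im\ell}.
\end{equation}
In addition $\Re\ell_T(k)\le C|k|$, because $|g_{k,\alpha}|\le|\alpha|e^{C|k|}$ on $K$.

\textbf{Step 1: $\ell_T$ is asymptotically linear along a sequence of scales.}
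Put $L_t(k)=\ell_T(tk)/t$. By \eqref{eq:decay} and \eqref{eq:logeq}, $\db L_t$ is bounded by $1$ and tends to $0$ in $L^2_{\rm loc}$, hence in $L^4_{\rm loc}$. On each disc centred at $0$, $L_t$ is therefore uniformly within $o(1)$ of a holomorphic function. That function has real part at most $C|k|+o(1)$, and it is $o(1)$ at the origin. By the Borel--Carath\'eodory inequality, some sequence $L_{t_j}$, $t_j\to\infty$, converges locally uniformly. The limit is entire, vanishes at $0$ and has real part at most $C|k|$. It equals $p_\lambda k$ for some $p_\lambda\in\C$.

\textbf{Step 2: $\ell_T=\ell_{p_\lambda}$.}
Let $z\ne p_\lambda$ and $\Delta=\ell_z-\ell_T$. By \eqref{eq:logeq}, $|\db\Delta|\le2|\Delta|$. On any disc, $\Delta$ is then a holomorphic function times the exponential of a continuous function. By \eqref{eq:ell} and Step 1, $\Delta$ has winding number $1$ on $|k|=t_j$ for large $j$. Its only zero is thus $k=0$.

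Now fix $k\ne0$. By \eqref{eq:ell}, the continuous map $z\mapsto\ell_z(k)$ is onto $\C$. It takes the value $\ell_T(k)$, and we have just seen that it can do so only at $z=p_\lambda$.

\textbf{Step 3: conclusion.}
Since $|E^\star_T|<|E_T|$, we have $|\Im(\ell_T^+-\ell_T^-)|\le\pi$. By Step 2 and \eqref{eq:ell}, this forces $p_+=p_-=:p$. Therefore $T(g_{k,\alpha})=g_{k,\alpha}(p)$ for all $k$ and $\alpha$.

The $m$-th derivative of $g_{k,\alpha}$ in $k_1$ at $k=0$ is a solution of the form $\alpha z^m+O(z^{m-1})$. By Liouville's theorem, these derivatives span all solutions of polynomial growth, so $T(g)=g(p)$ for all of them. A solution of the form $z+O(1)$ is a homeomorphism, and applying the hypothesis to it gives $p\in K$. \qed

\subsection{Locating the vertices of a network}
Below, limits along an ultrafilter always refer to a free ultrafilter on the index set. A sequence tends to zero if and only if it does so along every such ultrafilter.

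\begin{proposition}\label{prop:locate}
Let $K$ be a closed disc, and let $G_n$ be networks with positive solutions $\cX_n$. Let $\gamma_n$ map the boundary vertices of $\Lambda(G_n)$ to $K$, with consecutive images at distance $o(1)$ uniformly. Let $g\mapsto X_{n,g}$ be real-linear maps from $V_\vartheta$ to real solutions on $G_n$. Normalize $I_{n,g}=2H[\cX_n,X_{n,g}]$ to agree with $g\circ\gamma_n$ at a chosen boundary vertex, and assume that
\[
\max_{\partial\Lambda(G_n)}|I_{n,g}-g\circ\gamma_n|\to0\qquad\text{for every } g\in V_\vartheta .
\]
Then for any vertices $v_n$ and any ultrafilter there is $p\in K$ such that, along the ultrafilter, $I_{n,g}(v_n)\to g(p)$ for all $g\in V_\vartheta$ of polynomial growth.
\end{proposition}

\begin{proof}
The polygon $\gamma_n$ is contractible in $K$. So for large $n$, the polygon $I_{n,g}(\partial\Lambda)$ lies in any prescribed neighbourhood of $g(K)$ and has winding number zero around all points outside it. By Lemma~\ref{lem:degree}, the distance from $I_{n,g}(v_n)$ to $g(K)$ tends to zero. The limit $T(g)$ of $I_{n,g}(v_n)$ along the ultrafilter therefore satisfies the hypothesis of Theorem~\ref{thm:GKZ}.
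\end{proof}

\section{Proofs of convergence statements}

\subsection{Construction of the flat embedding}
We assume (M) and (E) and prove item (1) of Theorem~\ref{thm:disc}. The first task is to pass from two wired arcs to many.

For large $N$, put $\varepsilon=N^{-3/2}$ and $x_j=e^{2\pi ij/N}$, $1\le j\le N$. Let $\mathsf I_j$ be the closed arc of length $\varepsilon$ centred at $x_j$. The cross-ratio of the endpoints of $\mathsf I_i$ and $\mathsf I_j$ is $u_l=\sin^2(\varepsilon/2)/\sin^2(\pi l/N)$, where $l=|i-j|$. It is $O(1/N)$. By (E), the numbers $m_l=\Pi(u_l)$ satisfy, uniformly in $l$ as $N\to\infty$,
\begin{equation}\label{eq:m}
m_l=m_{N-l}=(1+o(1))\frac{c_0\,\varepsilon}{2\sin(\pi l/N)} .
\end{equation}

\begin{lemma}\label{lem:arcs}
Merge the spins of each arc $\mathsf I_j$ into one spin. For large $N$ and $n\ge n(N)$, the correlations of these $N$ spins are
\begin{equation}\label{eq:M}
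M_{ij}=m_{|i-j|}\big(1+O(N^{-1/2}\log N)\big),\qquad i\ne j .
\end{equation}
\end{lemma}

\begin{proof}
For $W\subset\{1,\dots,N\}$ and distinct $i,j\in W$, let $M^W_{ij}$ be the correlation when only the arcs indexed by $W$ are wired. It increases with $W$ by Griffiths' inequality. Put $C_{ij}=M^{\{i,j\}}_{ij}$. By (M), we may assume that $C_{ij}=m_{|i-j|}(1+O(1/N))$. Thus $C_{ij}\asymp N^{-1/2}/d(i,j)$, where $d$ is the cyclic distance.

Wire the whole arc from $\mathsf I_{i+1}$ to $\mathsf I_{i-1}$ that avoids $\mathsf I_i$. The resulting cross-ratio is $O(\varepsilon N)$, so (M) and (E) give
\begin{equation}\label{eq:apriori}
M^W_{ij}=O(N^{-1/4}).
\end{equation}

Let $l\in W\setminus\{i,j\}$. The quantity $M^W_{ij}-M^W_{il}M^W_{lj}$ is the covariance of the spins $i$ and $j$ given that the spin $l$ is $+1$. By the GHS inequality \cite{GHS}, it is at most their correlation after deleting the spin $l$. Hence
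\begin{equation}\label{eq:ghs}
M^W_{ij}\le M^{W\setminus\{l\}}_{ij}+M^W_{il}M^W_{lj}.
\end{equation}

Let $t_W=\max_{i\ne j}M^W_{ij}/C_{ij}$. We show by induction on $|W|$ that $t_W\le2$; this is trivial for $|W|=2$. Since $\min(C_{il},C_{lj})=O(C_{ij})$, the bounds \eqref{eq:apriori} and \eqref{eq:ghs} give $t_W\le2+O(N^{-1/4})t_W$. So $t_W\le3$. Iterating \eqref{eq:ghs} now gives
\[
M^W_{ij}\le C_{ij}+9\sum_{l\ne i,j}C_{il}C_{lj}=C_{ij}\big(1+O(N^{-1/2}\log N)\big).
\]
This closes the induction and proves the lemma.
\end{proof}

Let $N=N_n\to\infty$ slowly enough for Lemma~\ref{lem:arcs} to apply. We realize the wiring with finite couplings. Join consecutive boundary spins of $G_n$ by new edges outside the disc. Make these edges very strong within each $\mathsf I_j$ and very weak elsewhere. Keep one spin $\sigma_j$ of each $\mathsf I_j$ as a boundary spin. The result is a network $\widehat G_n$ with $\Lambda(G_n)\subset\Lambda(\widehat G_n)$, and we choose the new couplings so that \eqref{eq:M} holds for it.

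Put $x_j^{1/2}=e^{i\pi j/N}$, $\mathfrak m=c_0\varepsilon N/2$ and $\varrho^2=\pi/(2N\mathfrak m)$. Both $\mathfrak m$ and $\varrho^2$ are of order $N^{-1/2}$. For $f$ holomorphic near $\overline\D$, define a real solution on $\widehat G_n$ by
\[
X_f=\sum_jy_jX^{(j)},\qquad y_j=\varrho\,\Im\big(f(x_j)x_j^{1/2}\big).
\]
Normalize $H[X_f,X_g]$ to equal $\frac12\Re\int_0^1fg\,dz$ at $\sigma_N$.

\begin{proposition}\label{prop:flat}
The solution $\cX=X_1+iX_{-i}$ is positive. Let $\cS_n=H[\cX,\cX]$. For all polynomials $f,g$, uniformly over the vertices $v$ of $\Lambda(\widehat G_n)$,
\begin{equation}\label{eq:flat}
H[X_f,X_g](v)=\tfrac12\Re\int_0^{\cS_n(v)}fg\,dz+o(1).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: boundary values.}
Let $A^0_{ij}=\sgn(i-j)m_{|i-j|}$. Since $m_l=m_{N-l}$, the vector $(x_j^{k+1/2})_j$ is an eigenvector of $A^0$ with eigenvalue
\[
-i\sum_{l=1}^{N-1}m_l\sin\frac{(2k+1)\pi l}{N}.
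\]
For $0\le k<N$ we have $\sum_l\sin\frac{(2k+1)\pi l}N/\sin\frac{\pi l}N=N-1-2k$. By \eqref{eq:m}, the eigenvalue is therefore $-i\mathfrak m(1+o(1))$ for fixed $k$. It is $O((2k+1)\mathfrak m)$ for all $k\ge0$. By \eqref{eq:M}, each row of $A-A^0$ has absolute sum $O(\mathfrak mN^{-1/2}\log^2N)=o(\mathfrak m)$. Expanding $f$ in a power series, we obtain, uniformly in $j$,
\[
(Ay)_j=-\varrho\,\mathfrak m\big(\Re(f(x_j)x_j^{1/2})+o(1)\big).
\]
Let $y'$ be the vector associated with $g$. By \eqref{eq:bdry}, the increment of $H[X_f,X_g]$ between the two boundary faces next to $\sigma_j$ is
\[
2y_j(Ay')_j+2y_j'(Ay)_j=-\frac\pi N\big(\Im(f(x_j)g(x_j)x_j)+o(1)\big).
\]
This is the term of a Riemann sum for $\frac12\Re\int fg\,dz$ along the circle. The increment from a boundary spin to an adjacent boundary face is $O(\varrho^2)=o(1)$. So at $\sigma_j$ and at the two faces next to it,
\begin{equation}\label{eq:bflat}
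H[X_f,X_g]=\tfrac12\Re\int_0^{x_j}fg\,dz+o(1),
\end{equation}
for all $f,g$ holomorphic near $\overline\D$.

\textbf{Step 2: interior values.}
Let $g$ be a polynomial with $\Re g>0$ and $\Re(zg'/g)>-\frac12$ on $\overline\D$. The solution $\cX_g=X_g+iX_{-ig}$ has coefficients $-i\varrho\,g(x_j)x_j^{1/2}$. Their arguments increase strictly with $j$, by less than $\pi$ in total. By Lemma~\ref{lem:griffiths}, $\cX_g$ is positive. In particular, so is $\cX=\cX_1$.

By \eqref{eq:bflat}, the boundary values of $2H[\cX_g,X_f]$ are $\int_0^{x_j}fg\,dz+o(1)$. Fix vertices $v_n$ and an ultrafilter. Apply Proposition~\ref{prop:locate} with $\vartheta=0$, $K=\overline\D$ and the map $F\mapsto X_{F'/g}$ on entire functions. It gives a point $p_g\in\overline\D$ such that, along the ultrafilter,
\begin{equation}\label{eq:pg}
2H[\cX_g,X_f](v_n)\to\int_0^{p_g}fg\,dz\qquad\text{for all polynomials } f .
\end{equation}
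Put $p=p_1$. The real part of \eqref{eq:pg} for $g=1$ gives $2H[X_f,X_1](v_n)\to\Re\int_0^pf\,dz$. Using this with $f=g$ and $f=-ig$, we find $2H[\cX_g,X_1](v_n)\to\int_0^pg\,dz$. So $\int_p^{p_g}g\,dz=0$, and $\Re g>0$ forces $p_g=p$.

The polynomials $g$ considered above span all polynomials over $\R$. Taking real parts in \eqref{eq:pg}, we get $H[X_f,X_g](v_n)\to\frac12\Re\int_0^pfg\,dz$ for all polynomials $f,g$. In particular $\cS_n(v_n)\to p$. Since the vertices and the ultrafilter are arbitrary, \eqref{eq:flat} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}, item (1)]
By \eqref{eq:flat}, $\cQ_n=H[X_1,X_1]+H[X_{-i},X_{-i}]$ tends to zero uniformly. So all edge lengths tend to zero. By \eqref{eq:bflat}, the boundary polygon of $\widehat G_n$ converges to the unit circle, traversed once. The embedding is therefore proper over compact subsets of $\D$. Each added quad, and each boundary spin of $G_n$, is adjacent to a boundary face of $\widehat G_n$. Hence the added quads stay near the circle, and the boundary spins move by $o(1)$. We restrict $\cS_n$ to $\Lambda(G_n)$.
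\end{proof}

\subsection{Crossing probabilities in the bulk}\label{sub:cross}

\begin{proof}[Proof of Theorem \ref{thm:disc}, item (2)]
Define $\phi_n,\phi_R\in(0,\frac\pi2)$ by $\tan(\phi_n/2)=C(R_n)$ and $\sin^2\phi_R=u(R)$. Since $P(\sin^2\phi)=\tan(\phi/2)$, we must show that $\phi_n\to\phi_R$. Suppose first that $\phi_n\to\phi<\phi_R$ along a subsequence. Choose $\widetilde\phi\in(\phi,\phi_R)$ and put
\[
s=\tfrac12(\widetilde\phi-\phi),\qquad \alpha=\tfrac12(\widetilde\phi+\phi),\qquad b=\cos^2\alpha-\sin^2s=\cos\phi\cos\widetilde\phi>0 .
\]
We will construct a discrete primitive and a harmonic function with nearly the same boundary values. The first stays high along a path between the two free arcs. The second stays low along a path between the two wired arcs.

\textbf{Step 1: the discrete observable.}
Merge the spins of each wired arc of $R_n$, and the faces of each free arc, by gluing consecutive boundary corners. The glued graph has the same quads as $R_n$ and two boundary spins. Its boundary corners are the four marked ones.

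By \eqref{eq:bdry}, the boundary values of $X^{(1)}$ and $X^{(2)}$ are those of a single quad with parameter $\phi_n$. So there is a solution $X$ whose values at the marked corners, with lifts obtained by turning inside the graph, are
\[
\cos s,\qquad\cos(s+\phi_n),\qquad-\sin s,\qquad-\sin(s+\phi_n).
\]
Let $H=H[X,X]$. It is constant on the spins of each wired arc and on the faces of each free arc. With a suitable additive constant, its values on the four arcs converge to
\begin{equation}\label{eq:values}
0,\qquad\cos^2\alpha,\qquad b,\qquad\cos^2s .
\end{equation}

Call a \emph{chain} a sequence of vertices in which consecutive ones share a quad. Let $\mu$ and $\mu'$ be the merged faces of the second and fourth arcs. We claim that some chain joins $\mu$ to $\mu'$ with $H\ge H(\mu)$ along it.

The solution $X$ has opposite signs at the two boundary corners of $\mu$. By \eqref{eq:grow}, some face $v_1$ sharing a quad with $\mu$ has $H(v_1)>H(\mu)$. Let $Z$ be the set of vertices that can be reached from $v_1$ by chains on which $H>H(\mu)$. If $\mu'\notin Z$, then $Z$ contains only interior vertices of the glued graph. Let $v$ maximize $H$ on $Z$.

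Then $X$ vanishes at all corners of $v$. Indeed, otherwise a vertex sharing a quad with $v$ would be higher. This is clear if $v$ is a spin. If $v$ is a face, it follows from \eqref{eq:grow}, because $X$ changes sign around $v$. So $X$ vanishes on all quads at $v$, and all their vertices are maximizers in $Z$. Repeating this, we reach the boundary, which is a contradiction. The claim follows.

\textbf{Step 2: the harmonic function.}
Let $w_j=e^{2i\tau_j}$, where $(\tau_1,\dots,\tau_4)=(-s,\alpha,\frac\pi2-s,\frac\pi2+\alpha)$. Let $h$ be the bounded harmonic function in $\D$ with the values \eqref{eq:values} on the arcs $(w_1,w_2),\dots,(w_4,w_1)$. Its jump at $w_j$ is $(-1)^j\cos^2\tau_j=(-1)^j(1+w_j)^2/(4w_j)$. Comparing residues gives
\[
\partial h(w)=\mathrm{const}\cdot\frac{(1+w)^2}{(w^2-w_1^2)(w^2-w_2^2)} .
\]
Thus $h=\frac12\Re\int f_0^2\,dw$ with $f_0$ holomorphic in $\D$. Also, $\nabla h$ vanishes at the point $-1$ of the arc $(w_3,w_4)$, where $h=b$.

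By Hopf's lemma, $h<b$ at points of $\D$ arbitrarily close to $-1$. By the minimum principle, each component of $\{h<b\}$ reaches the open arc $(w_1,w_2)$. So there is a crosscut $\Gamma$ from $-1$ to $(w_1,w_2)$ on which $h\le b+\frac14\sin^2s$.

\textbf{Step 3: a discrete barrier.}
Put $e=\frac12(\phi_R-\widetilde\phi)$. The four points $\exp(2i(\tau_j+(-1)^je))$ have cross-ratio $\sin^2\phi_R$. Let $\psi:\overline R\to\overline\D$ be the conformal map sending the marked points to them. The images of the wired sides contain $[w_1,w_2]$ and $[w_3,w_4]$. The images of the free sides are compactly contained in $(w_2,w_3)$ and $(w_4,w_1)$.

Let $\eta=\frac1{20}\sin^2s$. Choose $t<1$ so close to $1$ that $h(tw)\le b+\frac12\sin^2s$ for $w\in\Gamma$, and that on each closed side of $R$ the function $h(t\psi)$ exceeds the corresponding value in \eqref{eq:values} minus $\eta$.

By Rad\'o's theorem \cite[Theorem~2.11]{Pom}, $\psi$ is a uniform limit on $\overline R$ of conformal maps $\psi_m$ onto $\D$, defined on Jordan domains containing $\overline R$. We have $h(t\psi_m)=\frac12\Re\int f_0(t\psi_m)^2\,t\psi_m'\,dz$, and $\psi_m'$ has a holomorphic square root. By Runge's theorem there is a polynomial $f$ such that, with a suitable constant of integration,
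\[
\Big|\tfrac12\Re\int f^2dz-h(t\psi)\Big|<\eta\qquad\text{on }\overline R .
\]
Since $\cS_n$ preserves orientation, it maps all of $R_n$ to within $o(1)$ of $\overline R$. By \eqref{eq:flat}, the primitive $H[X_f,X_f]$ approximates $\frac12\Re\int f^2dz$ on $R_n$. Let $Y$ be a perturbation of $X_f$, by a multiple of a solution without zeros, such that $X^2\ne Y^2$ at every corner of $R_n$. We take it so small that $H[Y,Y]-H[X_f,X_f]\to0$ uniformly.

\textbf{Step 4: comparison.}
Let $v$ maximize $\Delta=H-H[Y,Y]$ over the vertices of the unglued network $R_n$. We claim that $v$ is a boundary spin or a face of a free arc.

Suppose that $v$ is any other face. Then $X$ changes sign around $v$, because $v$ is an interior face of the glued graph. Let $c,c'$ be corners of one quad at $v$ where this happens. By maximality, $X^2>Y^2$ at $c$ and $c'$. So $X+Y$ and $X-Y$ have the sign of $X$ at both corners. Apply \eqref{eq:grow} to these two solutions. Since $\Delta=H[X+Y,X-Y]$, the opposite face of the quad has a larger value of $\Delta$, a contradiction. If $v$ is an interior spin, then $Y^2>X^2$ at its corners, and the same argument applies with $X$ and $Y$ exchanged. This proves the claim.

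At a boundary spin or a face of a free arc, $H$ is at most the value \eqref{eq:values} of that arc, up to $o(1)$. Hence $\Delta\le2\eta+o(1)$ everywhere on $R_n$.

Along a subsequence, the chains of Step 1 converge to a continuum in $\overline R$ joining the two free sides. On this continuum, $h(t\psi)\ge\cos^2\alpha-3\eta$. Its image under $\psi$ must meet $\Gamma$, where $h(t\,\cdot)\le\cos^2\alpha-\frac12\sin^2s$. This contradicts the choice of $\eta$. Therefore $\liminf\phi_n\ge\phi_R$.

\textbf{Step 5: duality.}
Exchange the roles of spins and faces. This replaces each $\phi_z$ by $\frac\pi2-\phi_z$ and each primitive by its negative. It also exchanges wired and free arcs, so $\phi_n$ and $\phi_R$ become $\frac\pi2-\phi_n$ and $\frac\pi2-\phi_R$. The barriers remain available, because $-\Re\int f^2dz=\Re\int(if)^2dz$. Steps 1--4 then give $\limsup\phi_n\le\phi_R$, which proves item (2).

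Finally, by item (1), $G_n$ itself is an approximation of $\D$. This gives $\Pi=P$.
\end{proof}

\subsection{Proofs in the full plane}
Let $\cX^\delta$ be the solution defining $\cS^\delta$. On each quad $z$, a real solution can be written uniquely as $X(c)=\Re(F(z)\cX^\delta(c))$. We call $F$ its $s$-holomorphic function. It differs from the one in \cite{Che,Mah25} by the constant factor $e^{-i\pi/4}$, which we absorb in the kernels as well. We use three known facts, all under the assumptions of Section~\ref{sub:plane}.
\begin{itemize}
\item[(a)] If $a^\delta\to a$ and the phases $\eta_{a^\delta}$ converge to $\eta$, then $F^\delta_{(a^\delta)}\to\pi^{-1}F^{[\eta]}_\vartheta(\cdot,a)$ locally uniformly away from $a$. Here $\eta_c$ is a fixed multiple of $\overline{\cX^\delta(c)}/|\cX^\delta(c)|$, and the kernel is real-linear in $\eta$. Real parts of solutions of \eqref{eq:V} solve a uniformly elliptic divergence-form equation $L_\vartheta u=0$. The real part of the primitive \eqref{eq:V} of $F^{[1]}_\vartheta(\cdot,a)$ is, up to a nonzero factor and an additive constant, the fundamental solution of $L_\vartheta$ with pole at $a$ \cite[Theorem~2.1, its proof, and Section~3]{Mah25}.
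\item[(b)] If the $s$-holomorphic functions of $X$ and $Y$ converge locally uniformly to $f_1$ and $f_2$, then, up to constants, $2H[X,Y]$ converges locally uniformly to $\int\Re(f_1f_2\,dz)+\Re(f_1\overline{f_2})\,d\vartheta$. This is \cite[Proposition~2.21]{Che}, after polarization.
\item[(c)] If $f$ is such a limit in a disc of radius $t$, and $g$ is its primitive \eqref{eq:V}, then $|f|\le C(\kappa)t^{-1}\operatorname{osc}g$ in the concentric disc of radius $t/2$. This follows from \cite[Theorem~6.17]{CLR}.
\end{itemize}

Fix a compactly supported $\kappa$-Lipschitz function $\widehat\vartheta$ that agrees with $\vartheta$ on $5\D$. We need the following form of Runge's theorem.

\begin{lemma}\label{lem:runge}
Every $g\in V_{\widehat\vartheta}$ is a locally uniform limit in $3\D$ of primitives $g_m$ of finite real combinations $f_m$ of the kernels $F^{[1]}_\vartheta(\cdot,a)$, $3<|a|<4$.
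\end{lemma}

\begin{proof}
Let $u=\Re g$. Let $\chi$ be a smooth function, compactly supported in $4\D$ and equal to $1$ near $3\overline\D$. The distribution $L_\vartheta(\chi u)$ belongs to $H^{-1}$, has compact support in $\{3<|a|<4\}$, and annihilates constants.

Mollify it. By the Lax--Milgram theorem, the finite-energy solutions with the mollified sources converge to $\chi u$ in energy, modulo constants. Each of them is the integral of the fundamental solution against its source \cite[Section~6]{TKB}. In $3\D$ it is therefore a locally uniform limit of Riemann sums. The interior estimates of Caccioppoli and De Giorgi--Nash give locally uniform convergence of these functions and of their conjugates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Let $\mathcal A=\{1<|z|<3\}$. Let $\mathcal N^\delta$ be the part of $\widetilde G^\delta$ inside $\gamma^\delta$. It is a network, because $\widetilde G^\delta$ is $2$-connected. By Euler's formula, the double covers of $G^\delta$ and $\widetilde G^\delta$ agree outside $\D$.

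\textbf{Step 1: discrete approximations of continuum solutions.}
The origami map extends to a continuous piecewise affine function. Its gradient on the triangle formed by an edge and the centre of an adjacent quad is the unit vector along that edge (see \cite[Section~2.1]{CW}). By \textsc{Lip}$(\kappa,\delta)$, every disc of radius much larger than $\delta$ therefore contains two corners whose directions differ by at least a constant depending on $\kappa$.

By (a), each kernel $F^{[1]}_\vartheta(\cdot,a)$ is then the limit of a bounded real combination of two functions $F^\delta_{(a^\delta)}$. By the hypothesis, when $3<|a|<4$ it is also the limit in $\mathcal A$ of the same combination of the $\widetilde F^\delta_{(a^\delta)}$.

Let $g\in V_{\widehat\vartheta}$, with $f$ as in \eqref{eq:V}. By (c), the functions $f_m$ of Lemma~\ref{lem:runge} form a Cauchy sequence locally uniformly in $3\D$, and their limit is $f$. A diagonal argument gives real solutions $X^\delta_g$ on the part of $\widetilde G^\delta$ inside $3\D$ whose $s$-holomorphic functions converge to $f$ locally uniformly in $\mathcal A$. We choose them on a Hamel basis of $V_{\widehat\vartheta}$ and extend linearly.

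\textbf{Step 2: the new embedding.}
Put $g_\alpha=\alpha z+\overline\alpha\widehat\vartheta$, for which $f=\alpha$. Define $\widetilde\cX^\delta=X^\delta_{g_1}+iX^\delta_{g_{-i}}$, so that $X^\delta_{g_\alpha}=\Re(\alpha\widetilde\cX^\delta)$.

The real and imaginary parts of $\cX^\delta$ have the $s$-holomorphic functions $1$ and $-i$. So for small $\delta$, all the solutions $(1-t)\cX^\delta+t\widetilde\cX^\delta$, $0\le t\le1$, are positive on the quads touching $\gamma^\delta$. The sum of the inner angles along $\gamma^\delta$ is continuous in $t$ and is a multiple of $2\pi$, so it is constant. At $t=0$ it is the sum of the angles of a simple polygon. By Lemma~\ref{lem:angles}, $\widetilde\cX^\delta$ is positive on all of $\mathcal N^\delta$.

Let $\widetilde\cS^\delta$ and $\widetilde\cQ^\delta$ be the associated maps. Normalize them to equal $\cS^\delta$ and $\vartheta\circ\cS^\delta$ at one vertex of $\gamma^\delta$.

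\textbf{Step 3: identification of the surface.}
By (b), the function $2H[\widetilde\cX^\delta,X^\delta_g]$, normalized at the same vertex, is uniformly within $o(1)$ of $g\circ\cS^\delta$ on $\gamma^\delta$. For $g=g_\alpha$ it equals $\alpha\widetilde\cS^\delta+\overline\alpha\widetilde\cQ^\delta$. This gives $\widetilde\cS^\delta-\cS^\delta\to0$ on $\gamma^\delta$. Counting winding numbers, we get properness over compact subsets of $2\D$.

Now apply Proposition~\ref{prop:locate} with $K=3\overline\D$. For any vertices $v^\delta$ and any ultrafilter, there is $p\in K$ such that
\[
\alpha\widetilde\cS^\delta(v^\delta)+\overline\alpha\widetilde\cQ^\delta(v^\delta)\to\alpha p+\overline\alpha\vartheta(p)\qquad\text{for all }\alpha\in\C .
\]
Hence $\widetilde\cS^\delta(v^\delta)\to p$ and $\widetilde\cQ^\delta(v^\delta)\to\vartheta(p)$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inj}]
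Let $g\in V_{\widehat\vartheta_1}$, and take $g_m$ from Lemma~\ref{lem:runge}. The same combinations of the kernels of $\vartheta_2$ have primitives that agree with $g_m$ on $\mathcal A$. By the maximum principle for quasiregular maps, these primitives converge locally uniformly in $3\D$. Their limit $\widetilde g$ solves \eqref{eq:V} for $\vartheta_2$ and agrees with $g$ on $\mathcal A$. It is the only such solution, so $g\mapsto\widetilde g$ is real-linear. This map sends $\alpha z+\overline\alpha\widehat\vartheta_1$ to $\alpha z+\overline\alpha\vartheta_2$.

Fix $q\in\D$ and put $T(g)=\widetilde g(q)$. The argument principle on $\{|z|=2\}$ shows that $T(g)\in g(2\overline\D)$. By Theorem~\ref{thm:GKZ}, there is $p\in2\overline\D$ with
\[
\alpha q+\overline\alpha\vartheta_2(q)=\alpha p+\overline\alpha\vartheta_1(p)\qquad\text{for all }\alpha\in\C .
\]
So $p=q$ and $\vartheta_2(q)=\vartheta_1(q)$.
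\end{proof}

\begin{thebibliography}{KLRR22}

\bibitem[AIM09]{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[ALP16]{ALP} K. Astala, M. Lassas and L. P\"aiv\"arinta, \emph{The borderlands of invisibility and visibility in Calder\'on's inverse problem}, Anal. PDE 9 (2016); arXiv:1109.2749.

\bibitem[AP06]{AP} K. Astala and L. P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. 163 (2006).

\bibitem[BC89]{BC} R. Beals and R. R. Coifman, \emph{Linear spectral problems, non-linear equations and the $\overline\partial$-method}, Inverse Problems 5 (1989).

\bibitem[Che20]{Che} D. Chelkak, \emph{Ising model and s-embeddings of planar graphs}, arXiv:2006.14559.

\bibitem[CCK17]{CCK} D. Chelkak, D. Cimasoni and A. Kassel, \emph{Revisiting the combinatorics of the 2D Ising model}, Ann. Inst. Henri Poincar\'e D 4 (2017).

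\bibitem[CLR23]{CLR} D. Chelkak, B. Laslier and M. Russkikh, \emph{Dimer model and holomorphic functions on t-embeddings of planar graphs}, Proc. Lond. Math. Soc. 126 (2023).

\bibitem[CS12]{CS} D. Chelkak and S. Smirnov, \emph{Universality in the 2D Ising model and conformal invariance of fermionic observables}, Invent. Math. 189 (2012).

\bibitem[CW26]{CW} D. Chelkak and Y. Wei, \emph{Strong RSW estimates for the FK-Ising model on s-embeddings}, arXiv:2610.11990.

\bibitem[Gal24]{Gal} P. Galashin, \emph{Amplituhedra and origami, I: tree level}, arXiv:2410.09574.

\bibitem[GP20]{GP} P. Galashin and P. Pylyavskyy, \emph{Ising model and the positive orthogonal Grassmannian}, Duke Math. J. 169 (2020).

\bibitem[Gle67]{Gle} A. M. Gleason, \emph{A characterization of maximal ideals}, J. Analyse Math. 19 (1967).

\bibitem[GHS70]{GHS} R. B. Griffiths, C. A. Hurst and S. Sherman, \emph{Concavity of magnetization of an Ising ferromagnet in a positive external field}, J. Math. Phys. 11 (1970).

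\bibitem[K\.Z68]{KZ} J.-P. Kahane and W. \.Zelazko, \emph{A characterization of maximal ideals in commutative Banach algebras}, Studia Math. 29 (1968).

\bibitem[KLRR22]{KLRR} R. Kenyon, W. Y. Lam, S. Ramassamy and M. Russkikh, \emph{Dimers and circle patterns}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[KS80]{KS} S. Kowalski and Z. S{\l}odkowski, \emph{A characterization of multiplicative linear functionals in Banach algebras}, Studia Math. 67 (1980).

\bibitem[Mah23]{Mah23} R. Mahfouf, \emph{Crossing estimates for the Ising model on general s-embeddings}, arXiv:2309.08470.

\bibitem[Mah25]{Mah25} R. Mahfouf, \emph{From the planar Ising model to quasiconformal mappings}, arXiv:2512.20361.

\bibitem[Par25]{Par} S. C. Park, \emph{Conformal invariance of the FK-Ising model on Lorentz-maximal s-embeddings}, preprint, 2025.

\bibitem[Pom92]{Pom} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

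\bibitem[Smi10]{Smi} S. Smirnov, \emph{Conformal invariance in random cluster models. I. Holomorphic fermions in the Ising model}, Ann. of Math. 172 (2010).

\bibitem[TKB13]{TKB} J. L. Taylor, S. Kim and R. M. Brown, \emph{The Green function for elliptic systems in two dimensions}, Comm. Partial Differential Equations 38 (2013).

\end{thebibliography}

\end{document}
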